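# Every hyperbolic group acts faithfully by $C^r$ diffeomorphisms on a closed manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that random groups do not act smoothly on compact manifolds. We prove that, for every finite $r$, every word-hyperbolic group embeds in the group of $C^r$ diffeomorphisms of a closed manifold. For a torsion-free group the manifold can be taken to be $S^{d-1}\times S^1$, with $d=O(r)$. Thus, in the density and triangular models, the conjecture fails in every finite differentiability class and at every density below $1/2$. In contrast, random triangular groups above density $1/3$ have no nontrivial action on the circle, even by homeomorphisms.

## 1. Introduction

### Previous results

Gromov's conjecture that a random group has no smooth action on any compact manifold is discussed in [FS] and [Fi]. At densities below $1/6$, random groups in Gromov's model are cubulated [OW], hence linear [Ag], so they do act. The real content of the conjecture is in the range where random groups have property (T), which includes all densities above $1/3$ [Żu, KK]. There are two kinds of evidence for it.

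*Dimension one.* Orlef proved that random groups have no nontrivial orientation-preserving action on the line. This holds in Gromov's model [Or1], and in the triangular model $\Gamma(n,p)$ when $p\ge(1+\varepsilon)n^{-2}\log n$ [Or2]. Here $\Gamma(n,p)$ has $n$ generators, and each cyclically reduced word of length three is a relator independently with probability $p$. Navas proved that a $C^{3/2+\varepsilon}$ action of a Kazhdan group on the circle has finite image [Na].

*Volume-preserving actions.* Fisher and Silberman [FS] showed that volume-preserving actions of random groups above density $1/3$ preserve a measurable Riemannian metric, and that for certain infinitely presented random groups they are trivial. Lee and Miller [LM] recently proved that a sufficiently differentiable action of a Kazhdan group which preserves a probability measure and a measurable metric factors through a compact group. To complete this approach, Fisher and Silberman conjectured that, in an appropriate model, every action of a random group on a compact manifold preserves a volume form [FS, Conjecture 4.3].

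To my knowledge, it was not known whether a random Kazhdan group has even a $C^1$ action with infinite image on a compact manifold.

### New results

**Theorem A.** *Let $\Gamma$ be an infinite word-hyperbolic group and let $r\ge1$ be an integer. Then $\Gamma$ acts faithfully by $C^r$ diffeomorphisms on a closed connected smooth manifold $M$, with the following properties.*

1. *The action is free and properly discontinuous on a nonempty invariant open set.*
2. *If $\Gamma$ is non-elementary, there is no invariant Borel probability measure.*
3. *If $\Gamma$ is torsion-free, one can take $M=S^{d-1}\times S^1$ for any $d\ge C_\Gamma\, r$, where $C_\Gamma$ depends only on $\Gamma$.*

Random groups below density $1/2$ are asymptotically almost surely (a.a.s.) infinite, torsion-free and hyperbolic [Ol, Żu]. This gives the following.

**Corollary B.** *Let $\Gamma$ be a random group in Gromov's model at density less than $1/2$, or in $\Gamma(n,p)$ with $p<n^{-3/2-\varepsilon}$. Then a.a.s., for every finite $r$, the group $\Gamma$ has a faithful $C^r$ action on some $S^{d-1}\times S^1$ that preserves no volume form.*

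So in these models the conjectures of Gromov and of Fisher–Silberman both fail in every class $C^r$ with $r<\infty$.

Theorem A also applies to groups that are far from linear.

- Cocompact lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, have infinite hyperbolic quotients all of whose finite-dimensional representations have finite image [Ka, §8]. These non-linear Kazhdan groups embed in $\mathrm{Diff}^r(M)$. The lattices therefore have $C^r$ actions with infinite kernel and infinite image.
- The non-sofic torsion-free hyperbolic group of the preprint [ST] embeds in $\mathrm{Diff}^r(S^{d-1}\times S^1)$ for large $d$.

The dimension in Theorem A depends on both $\Gamma$ and $r$. I do not settle the $C^\infty$ case, the case of a manifold fixed in advance, or infinitely presented models. For the circle, however, a short argument gives rigidity with no differentiability assumption.

**Theorem C.** *If $p\ge 9n^{-2}\log n$, then a.a.s. every homomorphism $\Gamma(n,p)\to\mathrm{Homeo}(S^1)$ is trivial.*

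The order of $p$ is optimal, since the group a.a.s. surjects onto $\mathbb Z$ when $p\le\frac1{25}n^{-2}\log n$ (see [Or2, §1]).

### Idea of the proof

Start with a proper action of $\Gamma$ on an open manifold $E$. We construct a diffeomorphism $f$ of $E$ whose inverse moves points $L$ steps along geodesics towards a base point. On the group this operation is many-to-one, so we record the lost information in $O(L)$ extra coordinates. With this much room, the derivative of $f^n$ grows at most like $\Lambda^n$, where $\Lambda$ is only $O(L)$.

By hyperbolicity, the choice of base point matters exponentially little at large distances. After $n$ iterations, $f$ therefore commutes with $\Gamma$ up to an error $e^{-\theta Ln/2}$. For large $L$ this beats any fixed power of $\Lambda^n$. Hence
$$\rho(g)=\lim_{n\to\infty}f^{-n}gf^n$$
exists in the $C^r$ topology outside a compact set. The limit action commutes with $f$, so it descends to the orbit space of $f$, which is compact.

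Several ingredients are classical. The limit is a wave operator, as in Nelson's proof of Sternberg's linearization theorem [Ne]. The comparison of rates is a bunching condition as in [HPS]. Thickening a non-invertible map to an embedding is the idea of Smale's solenoid. Averaging geodesics to obtain exponential decay goes back to Mineyev [Mi].

## 2. Moving along geodesics

In Sections 2–5, $\Gamma$ is an infinite hyperbolic group with word length $|\cdot|$. For $g,p\in\Gamma$, fix a geodesic from $g$ to $p$. For $t\ge0$, let $\gamma_{g,p}(t)$ be its vertex at distance $\min(\lfloor t\rfloor,|g^{-1}p|)$ from $g$. For $t<0$, put $\gamma_{g,p}(t)=g$.

A *flat model* consists of a compact connected smooth codimension-zero submanifold $W$ of the open unit ball in $\mathbb R^k$, and a connected regular covering $\pi:\widetilde W\to W$ with deck group $\Gamma$. We use the following conventions.

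- Distances in $\widetilde W$ are path distances for the lifted Euclidean metric. Derivatives are computed in the local coordinates $\pi$ and measured in operator norm. A map has *bounded derivatives* if its derivative of each positive order is bounded.
- Fix a collar $\partial W\times[0,6)$. Put $W_s=W\setminus(\partial W\times[0,s))$, $Y_s=\pi^{-1}(W_s)$, and $Y=\pi^{-1}(\operatorname{int}W)$. Thus $Y_4\subset Y_3\subset Y_2\subset Y_1$ are closed and cocompact in $Y$.
- A relatively compact fundamental domain gives an equivariant quasi-isometry $y\mapsto[y]$ from $\widetilde W$ to $\Gamma$. Fix a continuous function $\ell\ge0$ on $\widetilde W$ at bounded distance from $|[y]|$.

We will choose integer parameters $L$ and $m$. **Constants $C,C_i$ are independent of $L$, $m$ and $r$.** Constants $K$ may depend on these parameters, and on a group element, compact set or order of derivative fixed in the context. They never depend on the point or on the number of iterations.

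**Proposition 2.1.** *There are a flat model, a number $\theta>0$, and maps*
$$T_{p,t}:Y_3\to Y_2\qquad(p\in\Gamma,\ t\ge-1),$$
*jointly smooth in $(y,t)$ on $Y_3\times[j,j+1]$ for each integer $j\ge-1$, with the following properties.*

- **(T1)** *$T_{p,-1}$ is the inclusion, and $T_{gp,t}(gy)=gT_{p,t}(y)$.*
- **(T2)** *$[T_{p,t}y]$ is within distance $C$ of $\gamma_{[y],p}(t)$.*
- **(T3)** *$\|DT_{p,t}\|\le C(2+t)$.*
- **(T4)** *For $t\le L$, the derivatives in $(y,t)$ of each order are bounded uniformly in $p$.*
- **(T5)** *For fixed $q\in\Gamma$ and $t\le L$,*
$$\operatorname{dist}(T_{1,t}y,T_{q,t}y)+|\partial_tT_{1,t}y-\partial_tT_{q,t}y|\le Ke^{-\theta\ell(y)}.$$

*If $\Gamma$ is torsion-free, we can arrange that $Y$ is contractible and $\|DT_{p,t}\|\le C$.*

We prove this in Section 5, after deducing Theorem A from it.

## 3. Making the motion invertible

Fix $L\ge1$. By (T2), there is $C_0$ such that $\operatorname{dist}(y,T_{p,t}y)\le C_0L$ for $t\le L$. The first lemma encodes the position of $y$ relative to a point $z$, with constants independent of $L$.

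**Lemma 3.1.** *There is $C_1\ge5$ with the following property. For every $m\ge C_1L$ there is a smooth map $\psi:\widetilde W\times\widetilde W\to\mathbb R^m$, invariant under the diagonal action and with bounded derivatives, such that $|\psi|\le1$, $\|D\psi\|\le C_1$, and*
$$|\psi(y,z)-\psi(y',z)|\ge 1/C_1$$
*whenever $y\ne y'$, $\pi(y)=\pi(y')$, and both points are within $C_0L+1$ of $z$.*

*Proof.* Take a finite smooth partition of unity $(\varphi_i)_{i\in I}$ on $W$, subordinate to evenly covered open sets. Choose one sheet over each set. Let $\varphi_{i,g}$ equal $\varphi_i\circ\pi$ on the $g$-translate of that sheet, and zero elsewhere. Define
$$\psi(y,z)=\sum_{i,j,g,h}\varphi_{i,g}(y)\,\varphi_{j,h}(z)\,e(i,j,h^{-1}g),$$
where the vectors $e(\cdot)\in\mathbb R^m$ are chosen as follows.

At most $e^{CL}$ triples $(i,j,h^{-1}g)$ occur with nonzero coefficient when $\operatorname{dist}(y,z)\le C_0L+1$. Assign to these triples unit vectors whose pairwise inner products have absolute value at most $\varepsilon=1/(4|I|^2)$. Such vectors exist if $m\ge C_1L$ and $C_1$ is large. Indeed, for independent uniform vectors in $\{\pm m^{-1/2}\}^m$, a given pair fails with probability at most $2e^{-m\varepsilon^2/2}$. Assign zero to all other triples. The bounds on $\psi$ and its derivatives are immediate.

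For given $i$ and $y$, at most one $g$ has $\varphi_{i,g}(y)\ne0$. If $y'=g_0y$ with $g_0\ne1$, the corresponding element for $y'$ is $g_0g\neq g$. Thus $\psi(y,z)$ and $\psi(y',z)$ are convex combinations of *disjoint* sets of the chosen unit vectors, each of size at most $|I|^2$. Therefore
$$|\psi(y,z)-\psi(y',z)|^2\ge 2|I|^{-2}-4\varepsilon=|I|^{-2}.\qquad\square$$

Fix $m\ge C_1L$, and write $\psi_{p,t}(y)=\psi(y,T_{p,t}y)$. Choose $\sigma\in(0,1/10)$, independently of $L$ and $m$, such that $4\sigma(C_1+1)<1/C_1$ and the closed $10\sigma$-neighbourhood of $W_2$ in $\mathbb R^k$ lies in $\operatorname{int}W_1$. For $y\in Y_2$ and $|u|\le10\sigma$, the point $y+u$ is defined by lifting a segment.

For distinct $y,y'\in Y_3$ with $\pi(y)=\pi(y')$, and $t\le L$, Lemma 3.1 gives
$$\operatorname{dist}(T_{p,t}y,T_{p,t}y')\le4\sigma\quad\Longrightarrow\quad|\psi_{p,t}(y)-\psi_{p,t}(y')|>4\sigma.\tag{1}$$

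Write $B^k_s$ for the closed ball of radius $s$ about $0$ in $\mathbb R^k$, and put
$$E=Y\times\mathbb R^k\times\mathbb R^m,\qquad Q=Y_1\times B^k_2\times B^m_2,\qquad Q'=Y_4\times B^k_\sigma\times B^m_\sigma.$$
The group acts isometrically on $E$ through the first factor. We extend $\ell$ and $[\,\cdot\,]$ to $E$ using that factor.

**Lemma 3.2.** *There are smooth diffeomorphisms $\Phi_p$ of $E$, isotopic to the identity and supported in $Q$, with the following properties.*

1. *$\Phi_{gp}=g\Phi_pg^{-1}$, and $\Phi_p^{\pm1}$ have bounded derivatives.*
2. *On $Q'$,*
$$\Phi_p(y,u,v)=\big(T_{p,L}(y)+u,\ -\pi(y),\ v+\psi_{p,L}(y)\big).\tag{2}$$
3. *For fixed $q$, we have $\operatorname{dist}(\Phi_q\Phi_1^{-1}x,x)\le Ke^{-\theta\ell(x)}$ for all $x\in E$.*

*Proof.* We use two isotopies. For $s\in[0,1]$, define on a neighbourhood of $Q'$
$$J_s(y,u,v)=\big(y+su,\ (1-s)u-s\pi(y),\ v+s\psi(y,y)\big).$$
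These maps are equivariant, $J_0$ is the inclusion, and $J_s(Q')\subset\operatorname{int}Q$. On the quotient by $\Gamma$, the first two components form the linear map with block matrix $\left(\begin{smallmatrix}1&s\\-s&1-s\end{smallmatrix}\right)$. This is invertible, because $1-s+s^2>0$. So the quotient maps are embeddings.

Apply the isotopy extension theorem [Hi, Ch. 8] in $(\operatorname{int}Q)/\Gamma$, and lift. We obtain an equivariant diffeomorphism $G$, isotopic to the identity, supported in $Q$, and equal to $J_1$ on $Q'$. By cocompactness, $G^{\pm1}$ have bounded derivatives.

For the second isotopy, choose a smooth function $\eta$ on $\mathbb R^k$, equal to $1$ on $W_4$ and supported in $\operatorname{int}W_3$. Choose a smooth function $\zeta$ equal to $1$ on $[0,\sigma]$ and to $0$ on $[2\sigma,\infty)$. For $-1\le t\le L$, define a vector field on $E$ by
$$X_{p,t}(z,w,v)=\eta(-w)\sum_{y\in\pi^{-1}(-w)}\zeta\big(\operatorname{dist}(z,T_{p,t}y)\big)\,\zeta\big(|v-\psi_{p,t}(y)|\big)\,\big(\partial_tT_{p,t}y,\ 0,\ \partial_t\psi_{p,t}(y)\big).$$
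Every contributing $y$ is within $C_0L+1$ of $z$, so the sum is locally finite. By (1), at most one term is nonzero at any point.

The field is smooth in space, piecewise smooth in time, and supported in $Q$. By (T4), it is bounded and has bounded derivatives. Let $\Psi_p$ be its flow from time $-1$ to time $L$, and put $\Phi_p=\Psi_pG$. Assertion 1 follows from (T1) and these bounds.

For $(y,u,v)\in Q'$, consider the path
$$t\longmapsto\big(T_{p,t}(y)+u,\ -\pi(y),\ v+\psi_{p,t}(y)\big).$$
Along it, all cutoffs in the term indexed by $y$ equal $1$, so the other terms vanish by (1). The path is therefore an integral curve of $X_{p,t}$. It starts at $J_1(y,u,v)$, which proves assertion 2.

Finally, (T5) gives $|X_{1,t}(x)-X_{q,t}(x)|\le Ke^{-\theta\ell(x)}$. Along a trajectory of either field, $\ell$ changes by at most $K$. Since $\Phi_q\Phi_1^{-1}=\Psi_q\Psi_1^{-1}$, Gronwall's inequality gives assertion 3. $\square$

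Now choose a diffeomorphism $\alpha$ of $[0,6)$ with $\alpha(1)=4$, $\alpha(s)>s$ for $0<s<5$, and $\alpha(s)=s$ for $s\ge5$. Applying it to the collar coordinate gives an equivariant diffeomorphism $a$ of $\widetilde W$. Put
$$S(y,u,v)=\big(a(y),\ \sigma u/2,\ \sigma v/2\big).$$
Then $S$ commutes with $\Gamma$, $S(Q)=Q'$, and $\|DS^{\pm1}\|\le C$. Define
$$f=(\Phi_1\circ S)^{-1},\qquad Q_j=f^j(Q)\quad(j\in\mathbb Z).$$

Both $f$ and $f^{-1}$ have bounded derivatives. We have $f=S^{-1}$ outside $Q$, and $Q_j=S^{-j}(Q)$ for $j\ge0$. The sets $Q_j$ increase and their interiors cover $E$. For $j\ge0$ they are $\Gamma$-invariant and cocompact, hence complete. In particular, an $f$-orbit that leaves $Q$ never returns.

**Lemma 3.3.** *There is $\Lambda\ge2$, independent of $m$ and with $\Lambda\le CL$, such that*
$$\|Df^n\|\le K\Lambda^{|n|}\qquad(n\in\mathbb Z).\tag{3}$$
*If $\Gamma$ is torsion-free, we can take $\Lambda\le C$. Moreover,*
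$$\ell(f^{-1}x)\le\max(\ell(x)-L,0)+C_2\qquad(x\in Q),\tag{4}$$
*and for each fixed $g\in\Gamma$,*
$$\operatorname{dist}(f^{-1}gfx,\ gx)\le Ke^{-\theta\ell(x)}\,\mathbf 1_Q(x)\qquad(x\in E).\tag{5}$$

*Proof.* The derivative of (2) is
$$(\dot y,\dot u,\dot v)\longmapsto\big(DT_{p,L}\,\dot y+\dot u,\ -\dot y,\ \dot v+D\psi_{p,L}\,\dot y\big).$$
One inverts it by first reading off $\dot y$ from the second component. Thus it and its inverse have norm at most $C(1+\|DT_{p,L}\|)$.

By (T3), at points of $Q$ the derivative of $f^{-1}$ and its inverse matrix are bounded by a number $\Lambda$ of the required size. The same holds outside $Q_1$, where $f^{-1}=S$. On $Q_1\setminus Q$ they are bounded by $K$, and every orbit visits this set at most once. This proves (3).

Inequality (4) follows from (2) and (T2), because $a$ moves points by at most $C$. For (5), observe that
$$f^{-1}gf=\Phi_1g\Phi_1^{-1}=g\,\Phi_{g^{-1}}\Phi_1^{-1},$$
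and apply Lemma 3.2. $\square$

## 4. Proof of Theorem A

Choose $L>2C_2$ so large that
$$\Lambda^{4r+1}e^{-\theta L/2}<1.\tag{6}$$
This is possible because $\Lambda\le CL$. In the torsion-free case we can take $L\le Cr$. The dimension $d=2k+m$ can then be any integer at least $C_\Gamma r$.

### The manifold

The set $V=\{x\in Q:\ell(x)\le L\}$ is compact. By (4), $f^{-1}(V)\subset\operatorname{int}V$, and every point of $E$ eventually enters $V$ under $f^{-1}$. Put
$$A=\bigcap_{j\ge0}f^{-j}(V),\qquad\Omega=E\setminus A.$$
The set $A$ is compact and $f$-invariant. Every compact subset of $\Omega$ lies in $f^j(V)\setminus f^{-j}(V)$ for some $j$. Every orbit in $\Omega$ meets the compact set $V\setminus\operatorname{int}f^{-1}(V)\subset\Omega$. Hence $\langle f\rangle$ acts freely, properly and cocompactly on $\Omega$, and
$$M=\Omega/\langle f\rangle$$
is a closed smooth manifold.

To see that $M$ is connected, enlarge $V$ to a product $V'$ of a compact subset of $Y$ and a ball in $\mathbb R^{k+m}$. Then $E\setminus V'$ is connected. The set $\Omega$ is the union of the connected, pairwise intersecting sets $f^{-j}(E\setminus V')$.

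### Convergence in $C^0$

Fix $g\in\Gamma$ and a compact set $Z\subset\Omega$. Choose $n_0$ such that $f^j(Z)\cap V=\varnothing$ for all $j\ge n_0$.

Suppose that $x\in Z$ and $f^nx\in Q$. For $n_0\le j<n$ we have $f^jx\in Q\setminus V$, so $\ell(f^jx)>L$. Then (4) gives $\ell(f^{j+1}x)\ge\ell(f^jx)+L/2$. Thus, for $x\in Z$,
$$f^nx\in Q\quad\Longrightarrow\quad\ell(f^nx)\ge(n-n_0)L/2.\tag{7}$$

Put $\rho_n(g)=f^{-n}gf^n$. Apply (5) at $f^nx$, and then use (7) and (3). For $x\in Z$ and $0\le j\le n$, we obtain
$$\operatorname{dist}\big(f^j\rho_{n+1}(g)x,\ f^j\rho_n(g)x\big)\le K\Lambda^{n-j}e^{-\theta Ln/2}.\tag{8}$$

Each $\rho_n(g)$ preserves each complete set $Q_i$ with $i\ge0$, since $g$ preserves $Q_{i+n}$. Taking $j=0$ in (8), we conclude that $\rho_n(g)$ converges locally uniformly to a map $\rho(g):\Omega\to E$. Summing (8) over $n\ge j$ gives
$$\operatorname{dist}\big(f^j\rho(g)x,\ gf^jx\big)\longrightarrow0\qquad(j\to\infty).\tag{9}$$

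For $x\in\Omega$, the sequence $gf^jx$ leaves every compact subset of $E$. Since $A$ is compact and $f$-invariant, (9) shows that $\rho(g)x\notin A$. So $\rho(g)$ maps $\Omega$ to itself.

We may now pass to the limit in the identities
$$\rho_n(gh)=\rho_n(g)\rho_n(h),\qquad\rho_n(1)=\mathrm{id},\qquad\rho_{n+1}(g)=f^{-1}\rho_n(g)f.$$
It follows that $\rho$ is an action on $\Omega$ by homeomorphisms that commutes with $f$. It therefore descends to $M$.

### Convergence in $C^r$

We claim that for each $s\ge1$,
$$\|D^s\rho_n(g)\|\le K\Lambda^{2sn}.\tag{10}$$
Write $\rho_n(g)=F_{2n+1}\circ\dots\circ F_1$, where the factors are $n$ copies of $f$, then $g$, then $n$ copies of $f^{-1}$. By (3), any block of $j$ consecutive factors has first derivative bounded by $K\Lambda^j$.

Put $G_j=F_j\circ\dots\circ F_1$. We prove $\|D^sG_j\|\le K\Lambda^{sj}$ by induction on $s$. The case $s=1$ was just noted. For $s\ge2$, the chain rule gives
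$$D^sG_{j+1}=(DF_{j+1}\circ G_j)\,D^sG_j+R_j.$$
Here $R_j$ is a sum of boundedly many terms $(D^iF_{j+1}\circ G_j)(D^{s_1}G_j,\dots,D^{s_i}G_j)$, with $i\ge2$ and positive $s_1,\dots,s_i$ adding up to $s$. By induction, $\|R_j\|\le K\Lambda^{sj}$. Solving the recursion gives
$$\|D^sG_j\|\le K\sum_{i<j}\Lambda^{j-i-1}\Lambda^{si}\le K\Lambda^{sj}.$$
This proves (10).

Now let $Z$ be a closed coordinate ball in $\Omega$. Compose $\rho_{n+1}(g)$ and $\rho_n(g)$ with the coordinate map $\pi\times\mathrm{id}:E\to\mathbb R^d$, and let $u_n$ be their difference. The standard interpolation inequality, together with (8) and (10), gives
$$\|u_n\|_{C^r(Z)}\le K\|u_n\|_{C^0(Z)}^{1/2}\|u_n\|_{C^{2r}(Z)}^{1/2}\le K\big(\Lambda^{4r+1}e^{-\theta L/2}\big)^{n/2}.$$
This is summable by (6). Hence $\rho(g)$ is $C^r$, and so is its inverse $\rho(g^{-1})$.

### Faithfulness

For $x\notin Q$ and $n\ge0$, we have $f^ngx=S^{-n}gx=gf^nx$. Consequently $\rho(g)x=gx$.

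The nonempty open set $(\operatorname{int}Q_1)\setminus Q$ is $\Gamma$-invariant and injects into $M$. On it, $\Gamma$ acts by deck transformations. This proves faithfulness and assertion 1.

### Invariant measures

Suppose that $\lambda$ is an invariant probability measure on $M$. The $f$-orbits that leave $Q$ are parametrized by $Q_1\setminus Q$. There $\Gamma$ acts freely with a Borel fundamental domain. Since $\Gamma$ is infinite, this part of $M$ has $\lambda$-measure zero.

For any other $x\in\Omega$, the sequence $[f^nx]$ has bounded steps, and its word length grows linearly by (7). It therefore converges to a point $\xi(x)\in\partial\Gamma$. The map $\xi$ is Borel and $f$-invariant, and it is $\Gamma$-equivariant by (9). It pushes $\lambda$ forward to an invariant probability measure on $\partial\Gamma$. No such measure exists when $\Gamma$ is non-elementary. This proves assertion 2.

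### The torsion-free case

Now $Y$ is contractible. By Stallings [St], a product of two positive-dimensional contractible open manifolds of total dimension at least five is diffeomorphic to Euclidean space. So we identify $E$ with $\mathbb R^d$.

Choose a closed ball $B$ centred at $0$ with $V\subset\operatorname{int}B$, and choose $j\geq 1$ with $f^{-j}(B)\subset V$. The finite cover $M'=\Omega/\langle f^j\rangle$ of $M$ also carries the action, with the same properties. It is obtained from $B\setminus\operatorname{int}f^{-j}(B)$ by gluing the two boundary spheres with $f^{-j}$.

The map $f$ preserves orientation. By the disc theorem [Hi, Ch. 8], there is a diffeomorphism $h$ supported in $\operatorname{int}B$ such that $hf^{-j}(x)=x/2$ on a neighbourhood of $B$. This identifies $M'$ with
$$(\mathbb R^d\setminus\{0\})/(x\sim x/2)\cong S^{d-1}\times S^1.$$
Assertion 3 follows. $\square$

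## 5. Proof of Proposition 2.1

Let $P_R\subset\ell^2(\Gamma)$ be the Rips complex, viewed as the set of probability measures whose support has diameter at most $R$. By Rips' theorem, it is contractible for all large $R$.

### Step 1: averaged geodesics

Let $(p|q)=\frac12(|p|+|q|-|p^{-1}q|)$. Choose $\delta$ such that
$$(p|q)\ge\min\{(p|h),(h|q)\}-\delta$$
for all $p,q,h$, and choose $\theta>0$ with $e^{\theta\delta}\le2$. Frink's chain construction [BS, §2.2] gives a metric $\varrho$ on $\Gamma$ with
$$\tfrac14e^{-\theta(p|q)}\le\varrho(p,q)\le e^{-\theta(p|q)}\qquad(p\ne q).$$

For integers $j\ge0$, define probability measures $\nu_{p,j}$ as follows. If $|p|\le j$, take the point mass at $p$. If $|p|>j$, normalize the weights
$$w(h)=\max\{0,\ 2-e^{\theta j}\varrho(h,p)\},\qquad|h|=j.$$

In the second case, let $h_0$ be the vertex at distance $j$ on any geodesic from $1$ to $p$. Then $(h_0|p)=j$, so $w(h_0)\ge1$. If $w(h)>0$, then $(h|p)\ge j-\theta^{-1}\log8$, and so
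$$|h^{-1}h_0|\le2\theta^{-1}\log8+2\delta.\tag{11}$$

For fixed $j$, the map $p\mapsto\nu_{p,j}$ is Lipschitz with respect to $\varrho$. For pairs outside the ball of radius $j$, this follows from the formula, since the total weight is at least $1$. For other pairs $p\ne q$, it follows from $\varrho(p,q)\ge e^{-\theta j}/4$. Define $\nu_{p,t}$ for real $t\ge0$ by linear interpolation.

Suppose we are given a flat model and a smooth equivariant map $\chi:\widetilde W\to P_{R_0}$. Put
$$\mu_{p,t}(y)=\sum_{g\in\Gamma}\chi(y)(g)\;g\cdot\nu_{g^{-1}p,t}.$$
This family is equivariant in $(p,y)$, and $\mu_{p,0}=\chi$. It has three further properties.

**(a)** It takes values in $P_{R_1}$, where $R_1\ge R_0$ depends only on $\Gamma$ and $R_0$. Its support is within $C$ of $\gamma_{[y],p}(t)$. Both statements follow from (11) and the fellow-travelling of geodesics with nearby endpoints.

**(b)** Its derivatives in $(y,t)$ of each order are bounded independently of $p$ and of the interval $[j,j+1]$ containing $t$. Indeed, it is affine in $t$ there, and it depends on $y$ only through $\chi$.

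**(c)** For fixed $q$ and $t\le L$,
$$\|\mu_{1,t}(y)-\mu_{q,t}(y)\|+\|\partial_t\mu_{1,t}(y)-\partial_t\mu_{q,t}(y)\|\le Ke^{-\theta\ell(y)}.$$
This follows from the Lipschitz property and the bound $\varrho(g^{-1},g^{-1}q)\le e^{-\theta(|g|-|q|)}$.

### Step 2: smoothing

Let $\Gamma$ act orthogonally on Hilbert spaces $H$ and $H'$, and let $Z\subset P_R\times H$ be invariant and cocompact. Call a map $Z\to H'$ *regular* if it extends smoothly, with bounded derivatives, to a uniform neighbourhood of $Z$ in $\ell^2(\Gamma)\oplus H$.

Every continuous equivariant map $b:Z\to H'$ is a uniform limit of regular equivariant maps. To see this, choose finitely many $z_i\in Z$ whose orbits form an $\varepsilon$-net. Choose a smooth function $\omega\ge0$ equal to $1$ on $[0,2\varepsilon]$ and to $0$ beyond $3\varepsilon$, and take
$$b_\varepsilon(z)=\frac{\sum_{g,i}\omega(\|z-gz_i\|)\,b(gz_i)}{\sum_{g,i}\omega(\|z-gz_i\|)}.$$
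For small $\varepsilon$, only boundedly many terms are nonzero near any point, because sufficiently close elements of $P_R$ have intersecting supports. The denominator is at least $1$ on the $\varepsilon$-neighbourhood of $Z$. Hence $b_\varepsilon$ is regular. It converges uniformly to $b$, since $b$ is uniformly continuous.

Apply this to $\pi\circ\beta$, where $\beta:Z\to\operatorname{int}Y_2$ is continuous and equivariant. After an arbitrarily small equivariant perturbation of $\beta$, the map $\pi\circ\beta$ is regular. We then also call $\beta$ regular.

### Step 3: torsion-free groups

In this case $\Gamma$ has a finite $K(\Gamma,1)$. Embed it in a Euclidean unit ball, and let $W$ be a smooth regular neighbourhood. Let $\widetilde W$ be the universal cover, which is contractible.

An equivariant partition of unity gives a smooth map $\chi:\widetilde W\to P_{R_0}$ for some $R_0$. Take $R_1$ from (a). The group acts freely on $P_{R_1}$, and $\operatorname{int}Y_2$ is contractible. So there is an equivariant map $\beta:P_{R_1}\to\operatorname{int}Y_2$, which we take to be regular. Set
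$$T_{p,t}=\beta\circ\mu_{p,t}\qquad(t\ge0).$$
For $t\in[-1,0]$, use a smooth equivariant homotopy from the inclusion $Y_3\to\operatorname{int}Y_2$ to $\beta\circ\chi$, independent of $p$. It exists because the action is free and the target is contractible.

Property (T1) holds by construction. By cocompactness, $[\beta(\mu)]$ is within $C$ of the support of $\mu$, so (a) gives (T2). Property (b) gives (T4) and $\|DT_{p,t}\|\le C$. When $\ell(y)$ is large, (T5) follows from (c) and the regularity of $\beta$. When $\ell(y)$ is bounded, it follows from (T2) and (T4).

### Step 4: groups with torsion

We replace the Rips complex by a frame bundle on which $\Gamma$ acts freely. Choose $R_0$ such that $P_R$ is contractible for all $R\ge R_0$, and take $R_1$ from (a).

Lück and Oliver proved that every finite proper $\Gamma$-CW complex carries an equivariant complex vector bundle of positive rank whose fibres are multiples of the regular representations of the stabilizers [LO, Corollary 2.7]; see also [Pa, Theorem 1.1]. Take such a bundle over the barycentric subdivision of $P_{R_1}$, and let $N$ be its rank.

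This bundle embeds equivariantly in $P_{R_1}\times\mathcal H$, where $\mathcal H$ is a finite sum of copies of $\ell^2(\Gamma;\mathbb C)$. Such an embedding exists near each orbit, because every representation of a finite stabilizer embeds in a multiple of $\ell^2(\Gamma;\mathbb C)$. To get a global one, multiply finitely many local embeddings by invariant cutoffs and take their direct sum.

Let $\Pi(\mu)$ be the orthogonal projection onto the fibre over $\mu$. Apply Step 2 with $H'$ the space of self-adjoint Hilbert–Schmidt operators, and then take the spectral projection for the eigenvalues near $1$. This replaces the bundle by an equivariantly isomorphic one for which $\Pi$ is regular.

For $R\in\{R_0,R_1\}$, put
$$\mathcal F_R=\{(\mu,U):\mu\in P_R,\ U:\mathbb C^N\to\mathcal H\text{ a linear isometry onto }\operatorname{im}\Pi(\mu)\}.$$
The group acts freely, properly and cocompactly on these connected spaces. The quotient $\mathcal F_R/\Gamma$ is built by attaching finitely many pieces $\Delta\times(\Gamma_\Delta\backslash\mathrm U(N))$, one for each orbit of simplices. It therefore has the homotopy type of a finite complex. Since both Rips complexes are contractible, the inclusion $\mathcal F_{R_0}\subset\mathcal F_{R_1}$ is a homotopy equivalence, and so is the induced map of quotients.

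Let $W$ be a smooth regular neighbourhood of a finite complex homotopy equivalent to $\mathcal F_{R_0}/\Gamma$. Let $\widetilde W$ be the cover corresponding to $\mathcal F_{R_0}$. We obtain equivariant maps
$$(\chi,U_0):\widetilde W\to\mathcal F_{R_0},\qquad\beta:\mathcal F_{R_1}\to\operatorname{int}Y_2,$$
whose composite on $Y_3$ is equivariantly homotopic in $\operatorname{int}Y_2$ to the inclusion.

This property survives small perturbations, so we may take $\beta$ regular and $(\chi,U_0)$ smooth. To smooth $\chi$, approximate $y\mapsto\chi(y)(1)$ by a smooth nonnegative function supported where it is positive, extend by equivariance, and normalize. To smooth $U_0$, approximate it equivariantly, apply $\Pi(\chi)$, and orthonormalize.

We now transport frames along $\mu_{p,t}(y)$. Write $\Pi_t=\Pi(\mu_{p,t}(y))$, and solve
$$\partial_tU_{p,t}=\Xi\,U_{p,t},\qquad\Xi=(\partial_t\Pi_t)\Pi_t-\Pi_t(\partial_t\Pi_t),\qquad U_{p,0}=U_0(y).$$
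The operator $\Xi$ is skew-adjoint, and $\partial_t\Pi_t=\Xi\Pi_t-\Pi_t\Xi$. Hence the propagator is unitary and $(\mu_{p,t},U_{p,t})\in\mathcal F_{R_1}$.

By (b), $\|D_y\Xi\|\le C$. Duhamel's formula therefore gives
$$\|D_yU_{p,t}\|\le C(1+t).$$
For $t\le L$, the same formula bounds the derivatives of each order uniformly in $p$. Together with (c), it also gives
$$\|U_{1,t}-U_{q,t}\|+\|\partial_tU_{1,t}-\partial_tU_{q,t}\|\le Ke^{-\theta\ell(y)}.$$

Set $T_{p,t}=\beta(\mu_{p,t},U_{p,t})$ for $t\ge0$. On $[-1,0]$, use a smooth equivariant homotopy from the inclusion to $\beta(\chi,U_0)$. Properties (T1)–(T5) follow from these estimates as in Step 3. $\square$

## 6. Proof of Theorem C

In this section $n$ is the number of generators and $p\ge9n^{-2}\log n$.

First, a.a.s. every proper subgroup contains fewer than $n/2$ generators. This is the argument of [Or2, Lemma 4.1]. Suppose that a subgroup omits exactly $j$ generators, with $1\le j\le n/2$. Then there is no positive relator $abc$ with $a,b$ in the subgroup and $c$ outside it. The probability that this occurs for some set of generators is at most
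$$\sum_{j\ge1}n^je^{-pjn^2/4}=o(1).$$

Next, a.a.s. there is no subgroup of index two. Otherwise more than $n/2$ generators lie outside it, and no positive word of length three in them is a relator. This has probability at most $2^ne^{-pn^3/8}=o(1)$.

Assume both conclusions, and consider a nontrivial action on $S^1$. It preserves orientation. Choose a point $x$ that is not globally fixed, and let $B$ be the set of letters (generators and their inverses) that move $x$. Then $B=B^{-1}$ and $|B|>n$.

Identify $S^1\setminus\{x\}$ with $(0,1)$. For $a,b\in B$, define
$$e(a,b)=\operatorname{sign}(a^{-1}x-bx).$$
This is the cyclic orientation of the triple $(x,bx,a^{-1}x)$. Call $(a,b,c)\in B^3$ *good* if $e(a,b)=e(b,c)\ne0$.

Every relator $abc$ with letters in $B$ is good. Indeed, the triple $(x,bx,a^{-1}x)=(x,bx,bcx)$ consists of distinct points, and $b^{-1}$ carries it to a cyclic permutation of $(x,cx,b^{-1}x)$.

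At least a quarter of all triples are not good. To see this, choose $a,b,c,a'\in B$ independently and uniformly. If $(a,b,c)$ and $(b,c,a')$ are both good, then $e(a,b)=e(c,a')\ne0$. These two signs are independent. They are symmetrically distributed, because $e(b^{-1},a^{-1})=-e(a,b)$. So both triples are good with probability at most $1/2$, which proves the claim.

Each pair $(B,e)$ therefore excludes at least $n^3/4-O(n^2)$ cyclically reduced words from the set of relators. The pair is determined by $B$ and the weak ordering of the points $bx$, so there are at most $(2n+1)^{2n}$ possibilities. The probability that any of them is compatible with the relators is at most
$$(2n+1)^{2n}\exp\!\big(-p(n^3/4-O(n^2))\big)\le\exp\!\big((-\tfrac14+o(1))\,n\log n\big)\longrightarrow0.\qquad\square$$
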